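# Matrix completion with optimal noise amplification from $O(\mu rn\log n)$ entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Candès and Plan showed that nuclear norm minimization completes an incoherent low-rank matrix under adversarial noise, with an error bound $\sqrt n$ times that of an oracle. We close this gap. A polynomial-time algorithm attains $1+\varepsilon$ times the oracle error from $O_\varepsilon(\mu rn\log n)$ random entries. Both the constant $1$ and the order of the sample size are optimal. The guarantee holds at every noise level, does not involve the condition number, and tolerates an order-optimal fraction of arbitrary outliers. The algorithm constrains a factor, like the sparse power factorization of Lee, Wu and Bresler, with incoherence in place of sparsity. Its analysis rests on a new restricted isometry inequality for entry sampling.

## 1. Introduction

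### 1.1 The problem

Let $M\in\mathbb R^{n_1\times n_2}$ be a fixed matrix of rank at most $r$, where $r\ge1$. Put $n=\max(n_1,n_2)$ and $N=n_1+n_2$. Let $\Pi_1,\Pi_2$ be the orthogonal projections onto the column and row spaces of $M$. We assume only standard incoherence, with $\mu\ge1$:
$$(\Pi_1)_{ii}\le\theta,\quad(\Pi_2)_{jj}\le\theta\quad\text{for all }i,j,\qquad\theta=\frac{\mu r}{\min(n_1,n_2)} .$$

Each entry belongs to $\Omega$ independently with probability $p$, and $P_\Omega$ sets the other entries to zero. Thus $p\asymp\theta\log N$ corresponds to $\mu rn\log n$ samples. We observe
$$Y=P_\Omega M+S+Z,$$
where $S$ and $Z$ are supported on $\Omega$. The noise $Z$ is arbitrary. The outlier matrix $S$ is *$d$-sparse*: it has at most $d$ nonzero entries in each row and each column. An adversary may choose both after seeing $M$ and $\Omega$. The classical problem is the case $d=0$.

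We write $\|\cdot\|$, $\|\cdot\|_F$, $\|\cdot\|_*$ and $\|\cdot\|_\infty$ for the operator, Frobenius, nuclear and entrywise maximum norms, and $\circ$ for the entrywise product.

Put $\Delta=\|Z\|_F/\sqrt p$. An oracle that knows the tangent space at $M$ has worst-case error about $\Delta$ [2]. The question is whether an efficient algorithm can achieve $\|\hat M-M\|_F=O(\Delta)$.

A weaker version concerns *oblivious* noise. There $Y=P_\Omega(M+\Xi)$ for a matrix $\Xi$ fixed in advance, and the target error is $O(\|\Xi\|_F)$. Kelner, Li, Liu, Sidford and Tian [5, §1] raise this version explicitly.

### 1.2 Previous results

**No noise.** Order $\mu rn\log n$ samples are necessary [6]. Following Chen [7] and Ding and Chen [8], Hariri [9] and Yan et al. [10] recently proved that this many suffice for exact recovery.

**Arbitrary noise.** The best guarantees we know of are the following.

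| Source | Noise | Samples | Error |
|---|---|---|---|
| Candès–Plan [2] | adversarial | $\tilde O(nr)$ | $O(\sqrt{\min(n_1,n_2)}\,\Delta)$ |
| Keshavan–Montanari–Oh [4] | adversarial, small relative to $\sigma_r(M)$ | $\tilde O(nr^2)\operatorname{poly}(\kappa)$ | $O(\kappa^2\sqrt r\,\lVert Z\rVert/p)$ |
| Kelner et al. [5] | oblivious | $\tilde O(nr^{2+o(1)})$ | $O(r^{1.5+o(1)}\lVert\Xi\rVert_F)$ |
| **Theorem 1** | adversarial | $O_\varepsilon(\mu rn\log n)$ | $(1+\varepsilon)\Delta$ |
| **Corollary 2** | oblivious | $O_\varepsilon(\mu rn\log n)$ | $(1+\varepsilon)\lVert\Xi\rVert_F$ |

Here $\kappa$ is the condition number, and the first three rows suppress incoherence parameters. The bound in the second row can be as large as $\kappa^2\sqrt{r/p}\,\Delta$. Krahmer and Stöger [3] showed that the dimension factor in the first row reflects real ill-conditioning of the nuclear norm program.

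**Random noise.** The bounds of [11, 12] contain a term that does not vanish with the noise. The bound of [13] vanishes with the noise. However, it needs a sample size quadratic in $r$ and polynomial in $\kappa$, as well as a signal-to-noise condition.

**Outliers.** Cherapanamjeri, Gupta and Jain [14] tolerate a fraction of order $1/(\mu r)$ in each row and column, with a sample size quadratic in $r$.

### 1.3 New results

**Theorem 1.** There are absolute constants $C,c>0$ and a deterministic polynomial-time algorithm with the following property. Let $\varepsilon\in(0,1]$, let $\delta>0$, and let $d\ge0$ be an integer. Suppose that
$$p\ge\min\Big\{1,\ C\,\frac{\log(2/\varepsilon)}{\varepsilon^2}\,\theta\log N\Big\},\qquad d\le c\,\varepsilon^2\,\frac p\theta .\tag{1}$$
With probability at least $1-N^{-10}$ over $\Omega$, the following holds simultaneously for all $d$-sparse $S$ and all $Z$. On input $(Y,\Omega,p,r,\theta,d,\varepsilon,\delta)$, the algorithm returns $\hat M$ with
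$$\|\hat M-M\|_F\le(1+\varepsilon)\frac{\|Z\|_F}{\sqrt p}+\delta .\tag{2}$$
If $d=0$, the same output also satisfies
$$\|\hat M-M\|_F\le16\sqrt{\frac r\varepsilon}\;\frac{\|Z\|}{p}+\delta .\tag{3}$$

The parameter $\delta$ is numerical accuracy, and the running time is polynomial in $\log(1/\delta)$. The algorithm is not told the noise level. If an output of rank at most $r$ is wanted, truncating the SVD of $\hat M$ at most doubles the error.

For square matrices, (1) allows a fraction $d/(np)=c\varepsilon^2/(\mu r)$ of outliers. The case $p=1$ is a deterministic guarantee for noisy robust PCA.

**Corollary 2 (oblivious noise).** Fix any matrix $\Xi$ and let $Y=P_\Omega(M+\Xi)$. Suppose $p\ge C\varepsilon^{-4}\theta\log N$, and run the algorithm with $d=\lceil60\varepsilon^{-2}\log N\rceil$. With probability at least $1-3N^{-10}$,
$$\|\hat M-M\|_F\le(1+2\varepsilon)\|\Xi\|_F+\delta .$$

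**Corollary 3 (Gaussian noise).** Suppose each observed entry carries independent $\mathcal N(0,\sigma^2)$ noise and $p\ge\min\{1,C\theta\log N\}$. Run the algorithm with $d=0$ and $\varepsilon=1$. For every $\sigma$, with probability at least $1-3N^{-10}$,
$$\|\hat M-M\|_F\le C\sigma\sqrt{rn/p}+\delta .$$

This is the oracle rate for random noise [2]. It has no logarithmic loss, no dependence on $\kappa$, and no signal-to-noise condition.

### 1.4 The method and its sources

Lee, Wu and Bresler [1] recover matrices that are both sparse and low-rank from Gaussian measurements. Their idea is to impose the second structure on a *factor*, instead of adding a convex penalty on the matrix. They repeatedly fit a structured factor against the previous estimate, which they enlarge by concatenating an extra block. A restricted isometry property (RIP) then gives contraction down to a dimension-free multiple of the noise.

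We seek the same dimension-free stability and treat incoherence as the second structure. Our iteration resembles theirs, but the concatenated block is a free, penalized variable, and the left and right updates are imposed together. Each step is then a convex program.

Entry sampling does not satisfy the RIP used in [1], so we prove a substitute, Theorem 4. It is stated with a mixed factorization norm, as in [15]. Its proof borrows three further ideas:

- the log-determinant potential of Christiano [16];
- the use of uniform convexity in chaining, due to Talagrand and to Guédon and Rudelson [17];
- the separate treatment of entries by magnitude, due to Bourgain and to Haviv and Regev [18].

## 2. The algorithm

Normalize by setting
$$\mathcal A=p^{-1/2}P_\Omega,\qquad y=Y/\sqrt p,\qquad s^*=S/\sqrt p,\qquad z=Z/\sqrt p ,$$
so that $y=\mathcal AM+s^*+z$.

Call a matrix $A$ *flat* if every row has squared norm at most $\theta$ and $\|A\|_F^2\le r$. The projections $\Pi_1$ and $\Pi_2$ are flat.

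Call $\omega\in\mathbb R^{n_1\times n_2}$ *thin* if every row and every column has squared norm at most $d$. The indicator matrix $\omega^*$ of the support of $S$ is thin.

Define
$$\psi(X\mid X')=\min\Big\{\|B\|_F^2:\ X=\begin{bmatrix}A_0&A_1\end{bmatrix}\begin{bmatrix}X'\\B\end{bmatrix},\ \ A_0,A_1\text{ flat}\Big\},$$
$$\chi(s\mid s')=\min\big\{\|b\|_F^2:\ s=\omega_0\circ s'+\omega_1\circ b,\ \ \omega_0,\omega_1\text{ thin}\big\}.$$
The number of rows of $B$ is unrestricted. When $d=0$, the variable $s$ is fixed at zero and $\chi=0$.

Both functions are values of semidefinite programs. By Gram factorization, $\psi(X\mid X')$ is the minimum of $\operatorname{tr}H$ subject to
$$\begin{pmatrix}P&X-A_0X'\\(X-A_0X')^\top&H\end{pmatrix}\succeq0,\qquad P_{ii}\le\theta,\quad\operatorname{tr}P\le r,\quad A_0\text{ flat}.\tag{4}$$
Similarly, $\chi(s\mid s')$ is the minimum of $\sum_{ij}h_{ij}$ subject to
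$$(s-\omega_0\circ s')_{ij}^2\le q_{ij}h_{ij},\qquad q_{ij},h_{ij}\ge0,\qquad\omega_0\text{ thin},\tag{5}$$
where all row and column sums of $q$ are at most $d$. To see this, take $q=\omega_1\circ\omega_1$. In particular, the minima are attained, and $\psi$ and $\chi$ are convex in their first arguments.

**Algorithm.** Set $\lambda=\varepsilon/20$, $\zeta=\delta^2/4$ and $X_0=s_0=0$. Let $T$ be the least integer with
$$6^T\ge6N/\varepsilon+6\|y\|_F^2/\delta^2 .$$
For $t=0,\dots,T-1$, define
$$R_t(X,s)=\psi(X\mid X_t)+\psi(X^\top\mid X_t^\top)+\chi(s\mid s_t),$$
$$F_t(X,s)=\|\mathcal AX+s-y\|_F^2+\lambda R_t(X,s).$$
Let $(X_{t+1},s_{t+1})$ minimize $F_t$ to within additive error $\lambda\zeta$. Return $\hat M=X_T$.

Every iteration uses the same sample.

## 3. A restricted isometry inequality for entry sampling

Write $\Pi_i^\perp=I-\Pi_i$, and let $\mathcal T=\{L:\Pi_1^\perp L\Pi_2^\perp=0\}$ be the tangent space at $M$. The projection of the $(i,j)$ matrix unit onto $\mathcal T$ has squared norm at most $(\Pi_1)_{ii}+(\Pi_2)_{jj}$. Hence
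$$\|L\|_\infty^2\le2\theta\|L\|_F^2\qquad(L\in\mathcal T).\tag{6}$$

Let
$$\gamma(W)=\min\{\|B\|_F:\ W=AB,\ \text{every row of }A\text{ has norm at most }1\}.$$
For a matrix $D$, put $W=\Pi_1^\perp D\Pi_2^\perp$ and define
$$\Gamma(D)^2=\theta\|D\|_F^2+\gamma(W)^2+\gamma(W^\top)^2 .$$

**Theorem 4.** Let $p\in(0,1]$ and $\eta\in(0,1]$. With probability at least $1-N^{-10}$, every $D\in\mathbb R^{n_1\times n_2}$ satisfies
$$\Big|\,\|\mathcal AD\|_F^2-\|D\|_F^2\,\Big|\le\eta\|D\|_F^2+C_0\,\frac{\log(2/\eta)\log N}{\eta\,p}\,\Gamma(D)^2 ,$$
where $C_0$ is an absolute constant.

The proof describes $D$ at successively finer accuracies by short words. One budget bounds the word lengths at all accuracies together. This is why only one factor of $\log N$ appears.

### 3.1 A coding lemma

Let $\rho_k=2^{-k}$ and $K=\lceil2\log_2N\rceil$, so that $\rho_K\le N^{-2}$.

**Lemma 5.** There are an alphabet of at most $N^3$ letters and a decoding rule, depending only on $\mathcal T$ and $\theta$, with the following property. Every $D$ with $\Gamma(D)\le1$ satisfies $\|D\|_\infty\le3$. It can also be assigned nonempty words $\pi_0,\dots,\pi_K$, of lengths $\ell_0,\dots,\ell_K$, and matrices $\tilde D^0,\dots,\tilde D^K$ such that:

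1. the rule recovers $k$ and $\tilde D^0,\dots,\tilde D^k$ from $\pi_k$ alone;
2. $\|D-\tilde D^k\|_\infty\le\rho_k$ for every $k$;
3. $\sum_{k=0}^K\rho_k^2\ell_k\le1000$.

*Proof.* **Step 1: weights.** Write $D=L^*+W$ with $W=\Pi_1^\perp D\Pi_2^\perp$. Then $L^*$ is the orthogonal projection of $D$ onto $\mathcal T$, so $\theta\|L^*\|_F^2\le1$.

Regard the rows and columns as $N$ distinct vertices. Since $\gamma(W)\le1$ and $\gamma(W^\top)\le1$, each vertex $v$ has vectors $a_v,b_v$, in a common Euclidean space, such that
$$W_{ij}=\langle a_i,b_j\rangle=\langle a_j,b_i\rangle,\qquad\|a_v\|\le1,\quad\|b_v\|\le1,\quad\sum_v\|b_v\|^2\le2 .$$
Together with (6), this gives $\|D\|_\infty\le\sqrt2+1<3$.

Let $w_v$ be the smallest of $\rho_0,\dots,\rho_K$ that is at least $\|b_v\|$. Then $w_v\le\max(2\|b_v\|,\rho_K)$. With $V_k=\{v:w_v\ge\rho_k\}$, we get
$$\sum_vw_v^2\le8+N\rho_K^2\le9,\qquad\sum_{k=0}^K\rho_k^2|V_k|\le\frac43\sum_vw_v^2\le12 .\tag{7}$$

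Let $G^*$ be the Gram matrix of the $2N$ vectors $a_v$ and $b_v/w_v$. We index these by $v$ and $v'$ respectively. The point $x^*=(L^*,G^*)$ lies in the compact convex set
$$\mathcal C_0=\{(L,G):\ L\in\mathcal T,\ \theta\|L\|_F^2\le1,\ G\succeq0,\ \operatorname{diag}G\le1\}.$$

**Step 2: predictions.** For a matrix position $e$, name its two vertices $u,v$ so that $w_v\le w_u$. In a tie, let $v$ be the column. Then $W_e=w_vG^*_{uv'}$. Define a linear map $\mathcal P_k$ by
$$\mathcal P_k(L,G)_e=\begin{cases}L_e+w_vG_{uv'}&\text{if }u,v\in V_k,\\L_e&\text{otherwise.}\end{cases}$$
This map is determined by $V_0,\dots,V_k$. In the second case $|W_e|\le w_v\le\rho_k/2$. Therefore
$$\|D-\mathcal P_kx^*\|_\infty\le\rho_k/2 .\tag{8}$$

**Step 3: a potential.** For a vertex set $V$, let $G[V]$ be the principal submatrix on the indices $\{v,v':v\in V\}$. Put
$$\phi_V(G)=2|V|\log2-\log\det(I+G[V]),$$
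$$\Phi_k(L,G)=\theta\|L\|_F^2+\sum_{h=0}^k\rho_h^2\,\phi_{V_h}(G).$$
On $\mathcal C_0$ we have $1\le\det(I+G[V])\le2^{2|V|}$, where the upper bound is Hadamard's inequality. By (7),
$$0\le\Phi_0\le\Phi_1\le\dots\le\Phi_K\le1+24\log2<18\quad\text{on }\mathcal C_0 .\tag{9}$$

We claim that for all $x,\bar x\in\mathcal C_0$,
$$\Phi_k(\bar x)-\Phi_k(x)-\langle\nabla\Phi_k(x),\bar x-x\rangle\ge\tfrac1{10}\|\mathcal P_k(\bar x-x)\|_\infty^2 .\tag{10}$$

Write $\bar x-x=(\dot L,\dot G)$. At any point of the segment from $x$ to $\bar x$, put $U=I+G[V]$. The second derivative of $\phi_V$ along the segment equals
$$\|U^{-1/2}\dot G[V]U^{-1/2}\|_F^2 .$$
The columns of $U^{1/2}$ have squared norm at most $2$. So every entry of $\dot G[V]$ is at most $2\|U^{-1/2}\dot G[V]U^{-1/2}\|_F$ in absolute value. The second derivative is therefore at least $\|\dot G[V]\|_\infty^2/4$. By Taylor's formula, the first-order remainder of $\phi_V$ is at least $\|\dot G[V]\|_\infty^2/8$.

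Now fix a position $e$. By (6), the quadratic term of $\Phi_k$ contributes at least $\dot L_e^2/2$ to the left side of (10). If $u,v\in V_k$, then $w_v=\rho_h$ for some $h\le k$, and $u,v\in V_h$. The term with that index $h$ contributes at least $(w_v\dot G_{uv'})^2/8$. All other contributions are nonnegative. Since $\alpha^2/2+\beta^2/8\ge(\alpha+\beta)^2/10$, the claim follows.

**Step 4: the code.** The letters are the $N$ vertices, the $2n_1n_2$ signed positions, and a stop symbol. There are at most $N^3$ of them.

Start with $\mathcal C=\mathcal C_0$. In stage $k=0,\dots,K$, first write down the vertices of weight $\rho_k$. Then repeat the following.

- Let $x$ minimize $\Phi_k$ over $\mathcal C$. Break ties by a fixed rule depending only on $\Phi_k$ and $\mathcal C$.
- If $\|\mathcal P_k(x^*-x)\|_\infty\le\rho_k/2$, write the stop symbol, set $\tilde D^k=\mathcal P_kx$, and end the stage.
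- Otherwise, write a position $e$ and a sign such that $\pm\mathcal P_k(x^*-x)_e>\rho_k/2$. Then make the *cut*
$$\mathcal C\leftarrow\{\bar x\in\mathcal C:\ \pm\mathcal P_k(\bar x-x)_e\ge\rho_k/2\}.$$

The set $\mathcal C$ stays compact and convex, and it always contains $x^*$. First-order optimality of $x$ and (10) show that a cut in stage $k$ raises $\min_{\mathcal C}\Phi_k$ by at least $\rho_k^2/40$. By (9), passing to the next stage does not lower this minimum, and the minimum stays in $[0,18]$. So every stage ends, and the numbers $m_k$ of cuts satisfy
$$\sum_k\rho_k^2m_k\le720 .$$

Let $\pi_k$ be everything written in stages $0,\dots,k$. A decoder reading $\pi_k$ learns $V_0,\dots,V_k$ and can replay every minimization and every cut. This proves property 1. Property 2 follows from (8) and the stopping rule.

Stage $k$ writes $\#\{v:w_v=\rho_k\}+m_k+1$ letters. Since $\sum_{k\ge h}\rho_k^2\le\frac43\rho_h^2$,
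$$\sum_k\rho_k^2\ell_k\le\frac43\Big(9+720+\frac43\Big)<1000 .\qquad\blacksquare$$

### 3.2 Proof of Theorem 4

By homogeneity we may assume $\Gamma(D)=1$. Put $\Lambda=144/\eta$ and apply Lemma 5.

**Thresholding.** Let $D^k_e=\tilde D^k_e$ if $|\tilde D^k_e|\ge2\rho_k$, and let $D^k_e=0$ otherwise. Set $D^{-1}=0$ and $\rho_{-1}=2$. Superscripts on $D$ are indices. For $-1\le k\le K$,
$$|D_e-D^k_e|\le3\rho_k,\qquad|D^k_e|\le2|D_e|,\qquad D^k_e\ne0\ \Rightarrow\ |D_e|\ge\rho_k .\tag{11}$$

**Stopping.** Let $\tau(e)$ be the first $k\ge0$ with $|D^k_e|\ge\Lambda\rho_k$, or $K$ if there is none. For $0\le k\le K$ define
$$g_k(e)=\mathbf 1_{\{k\le\tau(e)\}}\big[(D^k_e)^2-(D^{k-1}_e)^2\big],\qquad f(e)=\sum_{k=0}^Kg_k(e)=(D_e^{\tau(e)})^2 .$$
The matrix $g_k$ is determined by the word $\pi_k$.

By (11), $|f(e)-D_e^2|\le9\rho_{\tau(e)}|D_e|$. Moreover, either $\rho_{\tau(e)}\le2|D_e|/\Lambda$ or $\tau(e)=K$. Using $|D_e|\le3$, we obtain
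$$|f(e)-D_e^2|\le\frac\eta8D_e^2+\frac{27}{N^2}.\tag{12}$$

Again by (11), $|g_k(e)|\le9\rho_k\cdot4|D_e|$. If $g_k(e)\ne0$, then
$$\rho_k\le|D_e|\le(\Lambda+3)\rho_{k-1}\le4\Lambda\rho_k .$$
For a given $e$, this holds for at most $\log_2(8\Lambda)$ values of $k$. Hence
$$\|g_k\|_\infty\le144\Lambda\rho_k^2,\qquad\sum_k\rho_k^{-2}\|g_k\|_F^2\le36^2\log_2(8\Lambda)\,\|D\|_F^2 .\tag{13}$$

**Union bound.** Let $\xi_e=p^{-1}\mathbf 1_{\{e\in\Omega\}}-1$ and $\beta=(\log N)/p$. The $\xi_e$ are independent and centered, with $|\xi_e|\le1/p$ and variance at most $1/p$. For a fixed matrix $g$ and an integer $\ell\ge1$, Bernstein's inequality gives
$$\Big|\sum_e\xi_eg(e)\Big|\le\sqrt{30\beta\ell}\,\|g\|_F+10\beta\ell\,\|g\|_\infty\tag{14}$$
except with probability $2N^{-15\ell}$.

The decoding rule does not depend on $\Omega$, and there are at most $N^{3\ell}$ words of length $\ell$. Also $\sum_{\ell\ge1}2N^{-12\ell}\le N^{-10}$. So, with probability at least $1-N^{-10}$, (14) holds with $(g,\ell)=(g_k,\ell_k)$ for all $D$ and all $k$ at once.

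On this event, sum (14) over $k$. Cauchy–Schwarz, (13) and property 3 of Lemma 5 give
$$\begin{aligned}\Big|\sum_e\xi_ef(e)\Big|&\le\sqrt{30\beta}\Big(\sum_k\rho_k^2\ell_k\Big)^{1/2}\Big(\sum_k\rho_k^{-2}\|g_k\|_F^2\Big)^{1/2}+1440\Lambda\beta\sum_k\rho_k^2\ell_k\\&\le C_1\sqrt{\beta\log(2/\eta)}\,\|D\|_F+C_1\beta/\eta\\&\le\frac\eta4\|D\|_F^2+C_2\frac{\beta\log(2/\eta)}\eta .\end{aligned}$$

**Conclusion.** Let $a=\big|\|\mathcal AD\|_F^2-\|D\|_F^2\big|$. By (12) and $n_1n_2\le N^2/4$,
$$a\le\Big|\sum_e\xi_ef(e)\Big|+\frac\eta8\big(\|\mathcal AD\|_F^2+\|D\|_F^2\big)+\frac{14}p .$$
The middle term is at most $a/8+(\eta/4)\|D\|_F^2$. Therefore
$$\frac78a\le\frac\eta2\|D\|_F^2+C_3\frac{\beta\log(2/\eta)}\eta ,$$
which proves the theorem. $\blacksquare$

## 4. Proof of Theorem 1

Write
$$\mathcal E(X,s)=\|X-M\|_F^2+\|s-s^*\|_F^2,\qquad\mathcal E_t=\mathcal E(X_t,s_t).$$

### 4.1 What the penalty controls

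The next lemma is deterministic and holds for any $(X_t,s_t)$.

**Lemma 6.** We have $R_t(M,s^*)\le2\mathcal E_t$. Moreover, for any $(X,s)$, put
$$D=X-M,\qquad Q=\mathcal E(X,s)+\mathcal E_t+R_t(X,s).$$
Then
$$\Gamma(D)^2\le7\theta Q,\qquad\|D\|_*\le\sqrt{3rQ},\qquad|\langle\mathcal AD,s-s^*\rangle|\le3\sqrt{d\theta/p}\;Q .$$

*Proof.* The first claim follows from the three representations
$$M=\Pi_1X_t+\Pi_1(M-X_t),$$
$$M^\top=\Pi_2X_t^\top+\Pi_2(M-X_t)^\top,$$
$$s^*=\omega^*\circ s_t+\omega^*\circ(s^*-s_t).$$

Now take an optimal representation $X=A_0X_t+A_1B$. Since $M\Pi_2^\perp=0$,
$$D=D\Pi_2+A_0(X_t-M)\Pi_2^\perp+A_1B\Pi_2^\perp .\tag{15}$$

*The bound on $\Gamma$.* By (15),
$$W=\Pi_1^\perp D\Pi_2^\perp=\begin{bmatrix}A_0&A_1&-\Pi_1\end{bmatrix}\begin{bmatrix}X_t-M\\B\\D\end{bmatrix}\Pi_2^\perp .$$
The rows of the left factor have squared norm at most $3\theta$. So
$$\gamma(W)^2\le3\theta\big(\mathcal E_t+\psi(X\mid X_t)+\|D\|_F^2\big).$$
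The same argument applies to $W^\top$. Adding the two bounds gives
$$\Gamma(D)^2\le\theta\big(7\|D\|_F^2+6\mathcal E_t+3R_t(X,s)\big)\le7\theta Q .$$

*The nuclear norm.* Apply the inequality $\|AB\|_*\le\|A\|_F\|B\|_F$ to each term of (15):
$$\|D\|_*\le\sqrt r\,\big(\|D\|_F+\|X_t-M\|_F+\|B\|_F\big)\le\sqrt{3rQ}.$$

*The cross term.* Let $\omega$ be thin, let $A$ be flat, and let $E$ have columns $E_j$. Then
$$\|\omega\circ(AE)\|_F^2\le\sum_{i,j}\omega_{ij}^2\,\theta\|E_j\|^2\le d\theta\|E\|_F^2 .$$
Apply this to the last two terms of (15), and its transposed form to $D\Pi_2$. We obtain
$$\|\omega\circ D\|_F\le\sqrt{3d\theta Q}\qquad\text{for every thin }\omega .$$

Take an optimal representation $s=\omega_0\circ s_t+\omega_1\circ b$. Let $\bar\omega$ be the indicator of the complement of the support of $S$. Then
$$s-s^*=\omega^*\circ(s-s^*)+\omega_0\circ\bar\omega\circ(s_t-s^*)+\omega_1\circ\bar\omega\circ b .$$
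Move each thin factor onto $D$ and apply Cauchy–Schwarz:
$$|\langle\mathcal AD,s-s^*\rangle|\le\sqrt{\frac{3d\theta Q}p}\,\big(\|s-s^*\|_F+\|s_t-s^*\|_F+\|b\|_F\big)\le3\sqrt{\frac{d\theta}p}\,Q .\qquad\blacksquare$$

### 4.2 Contraction

Work on the event of Theorem 4 with $\eta=\lambda/6$. This event does not depend on $S$ or $Z$.

Use the notation of Lemma 6. If $C$ in (1) is large enough, Theorem 4 and Lemma 6 give
$$\|\mathcal AD\|_F^2\ge\|D\|_F^2-\lambda Q/3 .$$
For $p=1$ this is trivial. If $c$ is small enough, Lemma 6 also gives $2|\langle\mathcal AD,s-s^*\rangle|\le\lambda Q/6$. Hence $J=\mathcal AD+s-s^*$ satisfies
$$\|J\|_F^2\ge\mathcal E(X,s)-\frac\lambda2Q\qquad\text{for all }(X,s).\tag{16}$$

Now take $(X,s)=(X_{t+1},s_{t+1})$ and write $R=R_t(X,s)$. Thus $Q=\mathcal E_{t+1}+\mathcal E_t+R$.

Compare $(X,s)$ with the point $(1-\lambda)(X,s)+\lambda(M,s^*)$. Near-optimality, convexity of $R_t$, and the bound $R_t(M,s^*)\le2\mathcal E_t$ give
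$$\|J-z\|_F^2+\lambda R\le\|(1-\lambda)J-z\|_F^2+\lambda\big((1-\lambda)R+2\lambda\mathcal E_t\big)+\lambda\zeta .$$
Expand and divide by $\lambda$:
$$(2-\lambda)\|J\|_F^2+\lambda R\le2\langle J,z\rangle+2\lambda\mathcal E_t+\zeta .\tag{17}$$

We bound the noise term in the form
$$2\langle J,z\rangle\le\|J\|_F^2+\frac\lambda2Q+\nu .\tag{18}$$
This always holds with $\nu=\|z\|_F^2$.

If $d=0$, it also holds with $\nu=6r\|Z\|^2/(\lambda p^2)$. Indeed, in that case $J=\mathcal AD$, and Lemma 6 gives
$$2\langle J,z\rangle=\frac{2\langle D,Z\rangle}p\le\frac{2\sqrt{3rQ}\,\|Z\|}p\le\frac\lambda2Q+\frac{6r\|Z\|^2}{\lambda p^2}.$$
For either choice of $\nu$ we have $\|z\|_F^2\le N\nu$.

Insert (18) and then (16) into (17):
$$(1-\lambda)\mathcal E_{t+1}-\lambda Q+\lambda R\le\nu+\zeta+2\lambda\mathcal E_t .$$
The terms in $R$ cancel, which leaves
$$(1-2\lambda)\,\mathcal E_{t+1}\le\nu+\zeta+3\lambda\,\mathcal E_t .\tag{19}$$
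Since $3\lambda/(1-2\lambda)\le1/6$ and $1/(1-5\lambda)\le1+\varepsilon/3$, iteration gives
$$\mathcal E_T\le(1+\varepsilon/3)(\nu+\zeta)+6^{-T}\mathcal E_0 .$$

To bound $\mathcal E_0$, apply (16) with $t=0$ and $(X,s)=(0,0)$. Then $Q=2\mathcal E_0$ and $J=z-y$, so
$$\mathcal E_0\le\frac{\|z-y\|_F^2}{1-\lambda}\le3\|y\|_F^2+3\|z\|_F^2 .$$
By the choice of $T$, we get $6^{-T}\mathcal E_0\le\delta^2/2+\varepsilon\nu/2$. Therefore
$$\mathcal E_T\le(1+\varepsilon)\nu+\tfrac56\delta^2 .\tag{20}$$

The first choice of $\nu$ gives (2). The second gives (3), because $6(1+\varepsilon)/\lambda\le240/\varepsilon$.

### 4.3 Running time

By (4) and (5), each iteration minimizes a convex quadratic over a semidefinite-representable set of polynomial size. Its data are rational in the variables $X$ and $\sqrt p\,s$.

Since $F_t(0,0)=\|y\|_F^2$, we may bound the total penalty by $1+\|y\|_F^2/\lambda$. This makes the feasible set explicitly bounded. It also has an explicit interior point: set $X$, $s$, $\omega_0$ and both matrices $A_0$ to zero, take the diagonal blocks in (4) to be small multiples of the identity, and take $q$ and $h$ small and positive. The ellipsoid method [19] therefore finds a feasible $\lambda\zeta$-minimizer in polynomial time.

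The norms of the iterates grow at most exponentially in $t$, by the definitions of $\psi$ and $\chi$. To keep bit lengths polynomial, round each iterate to a fixed grid, with Euclidean error at most $\delta/25$. The bound on $\sqrt{\mathcal E_{t+1}}$ given by (19) is an increasing, $\frac12$-Lipschitz function of $\sqrt{\mathcal E_t}$. So rounding adds at most $2\delta/25$ to the final error. Since $\sqrt{5/6}+2/25<1$, the bounds (2) and (3) still follow from (20). $\blacksquare$

## 5. Proofs of the corollaries

**Proof of Corollary 2.** We use the following Chernoff bound. A sum of independent variables in $[0,b]$, with mean at most $m$, exceeds $(1+u)m$ with probability at most $e^{-u^2m/(3b)}$ for $0<u\le1$.

Assume $\Xi\ne0$, since otherwise Theorem 1 applies directly. Call a position $e$ *heavy* if $\Xi_e^2>(2p/d)\|\Xi\|_F^2$. Let $S$ consist of the sampled heavy entries of $\Xi$, and let $Z$ consist of its other sampled entries.

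There are at most $d/(2p)$ heavy positions. So at most $d$ of them are sampled, except with probability $e^{-d/6}\le N^{-10}$. In that case $S$ is $d$-sparse.

Next, $\|Z\|_F^2/p$ is a sum of independent variables in $[0,2\|\Xi\|_F^2/d]$ with mean at most $\|\Xi\|_F^2$. It is therefore at most $(1+\varepsilon)\|\Xi\|_F^2$, except with probability $e^{-\varepsilon^2d/6}\le N^{-10}$.

For large $C$, the hypothesis on $p$ implies (1). Now apply (2) and the inequality $(1+\varepsilon)^{3/2}\le1+2\varepsilon$. $\blacksquare$

**Proof of Corollary 3.** The hypothesis implies $np\ge\log N$. By Bernstein's inequality, every row and column contains $O(np)$ samples, except with probability $N^{-10}$. Condition on such an $\Omega$.

Bandeira and van Handel [20] prove that a matrix with independent $\mathcal N(0,b_{ij}^2)$ entries has expected operator norm
$$O\Big(\max_i\big(\textstyle\sum_jb_{ij}^2\big)^{1/2}+\max_j\big(\sum_ib_{ij}^2\big)^{1/2}+\max_{ij}|b_{ij}|\sqrt{\log N}\Big).$$
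Thus $\mathbb E\|Z\|=O(\sigma\sqrt{np})$.

The norm $\|Z\|$ is a $\sigma$-Lipschitz function of independent standard Gaussians. Gaussian concentration gives $\|Z\|=O(\sigma\sqrt{np})$, except with probability $N^{-10}$. Now apply (3). $\blacksquare$

## 6. Sharpness and limitations

**The constant in (2).** Let $M_\pm=\pm\mathbf 1\mathbf 1^\top$ and $Z_\pm=-P_\Omega M_\pm$. Both instances produce $Y=0$. So any estimate is at distance at least $\sqrt{n_1n_2}$ from one of the two matrices. On the other hand,
$$\|Z_\pm\|_F/\sqrt p=\sqrt{|\Omega|/p}=(1+o(1))\sqrt{n_1n_2}$$
with high probability. No estimator can therefore replace $1+\varepsilon$ by a constant below $1$. Taking $\Xi=-M_\pm$ shows the same for Corollary 2.

**The sample size.** Order $\mu rn\log n$ samples are necessary even without noise, in the regime $\mu r\log n=o(n)$. See [6] and [10, Proposition 3].

**The number of outliers.** Suppose $p\ge\theta\log N$. Let $M$ be the indicator of a square block of side $\lceil1/\theta\rceil$. This matrix satisfies the incoherence assumption. With high probability, $P_\Omega M$ is $O(p/\theta)$-sparse. The outliers $S=-P_\Omega M$ then make $M$ indistinguishable from the zero matrix. So the order $p/\theta$ in (1) cannot be improved.

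**Limitations.** The algorithm solves semidefinite programs and does not match the nearly linear running time of [5]. It needs upper bounds on the rank and the incoherence. We do not claim that the dependence on $\varepsilon$ is optimal.
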